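\documentclass[a4paper,11pt,oneside]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pres}[2]{\langle {#1}\ |\ {#2} \rangle}
\newcommand{\gen}[1]{\langle {#1} \rangle}
\newcommand{\dm}{\diamond}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\title{Cyclic presentations of the trivial group and of Labelled Oriented Graph groups cannot be recognised}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a cyclic presentation defines the trivial group, or whether it defines a finite group. This holds for each even number of generators, and so already for presentations $\pres{x_0,x_1}{w(x_0,x_1),w(x_1,x_0)}$ of perfect groups. We deduce that no algorithm decides whether a cyclically presented group with infinite cyclic abelianisation is a Labelled Oriented Graph (LOG) group, or whether it is a knot group. We also show that every finitely presented group embeds in a perfect cyclically presented group with two generators. The proofs rest on a method for making one palindromic relation, imposed on a fixed one-relator group, imply arbitrarily many others.
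\end{abstract}

\noindent \textbf{Keywords:} cyclically presented group, triviality problem, LOG group, knot group, palindrome, undecidability.

\noindent \textbf{MSC:} 20F05, 20F10 (primary); 20E06, 20F06, 57M05 (secondary).

\section{Introduction}

Let $F_n$ be the free group with basis $x_0,\ldots,x_{n-1}$ and let $\theta$ be the \emph{shift}, the automorphism that permutes this basis cyclically. A word $w\in F_n$ determines the \emph{cyclically presented group}
\[ G_n(w)=\pres{x_0,\ldots,x_{n-1}}{w,\theta(w),\ldots,\theta^{n-1}(w)}.\]
A \emph{Labelled Oriented Graph (LOG) group} is a group with a finite presentation in which each relation has the form $z^{-1}xz=y$ for generators $x,y,z$. Its abelianisation is free abelian, and is infinite cyclic exactly when the graph with an edge from $x$ to $y$ for each relation is connected. Knot groups of all dimensions are connected LOG groups \cite{Simon}.

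Two recognition questions recur in the study of the groups $G_n(w)$. The first asks which of them are trivial, or finite. It goes back to Higman's groups $G_n(x_1^{-1}x_0x_1x_0^{-2})$, which are trivial for $n=2,3$ and infinite for $n\geq 4$ \cite{Higman}, and it has been pursued by computer searches \cite{EHT,HavasRobertson}. The second asks which of them are LOG groups \cite{NW,WilliamsLOG}. Both are usually approached through the abelianisation, which is presented by a circulant matrix. In this way Odoni \cite{Odoni} and Cremona \cite{Cremona} studied when $G_n(w)$ is perfect. Noferini and Williams \cite{NW} studied when $G_n(w)^{\mathrm{ab}}$ is free abelian, and classified the LOG groups among the generalized Fibonacci groups $H(r,n,s)$ and the Sieradski groups. In those two families the abelianisation settles the question. We show that in general no computable invariant settles either question.

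\begin{theorem}\label{thm:main}
Let $U$ be a finitely presented group. There is an algorithm that takes a word $u$ in the generators of $U$ and returns $w\in F_2$ such that $G_2(w)$ is perfect, is trivial if $u=1$ in $U$, and is infinite otherwise.
\end{theorem}

By the Novikov--Boone theorem (see \cite[Section IV.7]{LS}) we may choose $U$ to have unsolvable word problem. Since $G_{2k}(w(x_0,x_k))$ is the free product of $k$ copies of $G_2(w)$, we obtain:

\begin{corollary}\label{cor:main}
Let $n\geq 2$ be even. No algorithm decides, given $w\in F_n$, whether $G_n(w)$ is trivial, and none decides whether it is finite.
\end{corollary}

Our method needs a symmetry of order two, and we leave the case of a fixed odd $n\geq 3$ open.

The triviality problem for arbitrary finite presentations is unsolvable by the Adian--Rabin theorem (see \cite[Section IV.4]{LS}). The closest results that we know of in the literature are those of Kegel, Li and Ren \cite{KLR}, who prove unsolvability for presentations with $4$ generators and $11$ relators, and with $2$ generators and $10$ relators. For balanced presentations the question is due to Magnus \cite[Problem FP1]{BMS}, and Bridson \cite{Bridson} obtained very large lower bounds on the complexity of trivialising them. Theorem \ref{thm:main} covers the balanced case. The difficulty peculiar to cyclic presentations is that only one relator can be chosen.

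Our starting point is the classical device of merging two relations $r_1=1$, $r_2=1$ into $r_1=r_2$ and then arguing that this element is central. It is used for finite groups in, for example, \cite{CampbellRobertson,GKKL}. We apply it to palindromic relations in the one-relator group
\[ \Lambda=\pres{p,s}{p^2sp^2=sp^2s}.\]

In Section \ref{sec:reversal} we collect facts about palindromes. In Section \ref{sec:chains} we introduce certain systems of relations, called chains. We show that a palindromic presentation can be encoded in a chain (Lemma \ref{lem:encode}) and, in the key step, that a chain can be encoded in a shorter one (Lemma \ref{lem:shorten} and Corollary \ref{cor:shorten}). In Section \ref{sec:Lambda} we deduce that it is undecidable whether the quotient of $\Lambda$ by one palindrome is cyclic (Corollary \ref{cor:dichotomy}). In Section \ref{sec:trivial} we pass to cyclic presentations, prove Theorem \ref{thm:main}, and show that every finitely presented group embeds in some $G_2(w)$ (Theorem \ref{thm:embed}). In Section \ref{sec:LOG} we show that LOG groups cannot be recognised among the groups $G_2(w)$ that abelianize to $\Z$ (Theorem \ref{thm:LOG}).

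We write $g^h=h^{-1}gh$, $[g,h]=g^{-1}g^h$ and $[g,h,k]=[[g,h],k]$.

\section{Groups with a reversal}\label{sec:reversal}

A \emph{reversal} of a group $G$ is a map $g\mapsto g^*$ with $(gh)^*=h^*g^*$ and $g^{**}=g$. A group with a reversal is a \emph{$*$-group}, and an element $h$ with $h^*=h$ is a \emph{palindrome}. A \emph{$*$-homomorphism} is one that commutes with the reversals, and embeddings of $*$-groups will always be $*$-homomorphisms. Free groups, and $\Lambda$, carry the reversal that fixes the given generators. Imposing a relation $h=k$ between palindromes on a $*$-group gives a $*$-group. Set
\[ h\dm g=g^*hg.\]
This is a right action of $G$ on itself that preserves the set of palindromes. We call $h$ and $h\dm g$ \emph{congruent}. A palindrome $h$ is congruent to $h^{-1}=h\dm h^{-1}$.

We will need a palindromic form of a standard small cancellation embedding. Call a word
\[ \gamma(y,x)=xy^{e_1}xy^{e_2}\cdots xy^{e_n}x\]
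\emph{admissible} if $n\geq 100$, $e_i=e_{n+1-i}\neq 0$ for all $i$, and $|e_i|=|e_j|$ only when $j\in\{i,n+1-i\}$.

\begin{lemma}\label{lem:sc}
Let $\gamma_1,\ldots,\gamma_l$ be admissible words, no two of which have a value $|e_i|$ in common. Let $z,y,g_1,\ldots,g_l$ be palindromes of a $*$-group $T$, where $z$ is central and $y$ has infinite order modulo $\gen{z}$. Then $T$ embeds in a $*$-group in which $z$ is central and which contains a palindrome $x$ such that $x^2=z$, $\gamma_j(y,x)=g_j$ for all $j$, and $y^{-1}y^x$ has infinite order.
\end{lemma}

\begin{proof}
Let $Z=\gen{z}$ and let $X=\gen{Z,x}$ be the abelian group in which $Z$ has index $2$ and $x^2=z$. Then $T*_ZX$ is a $*$-group with $x^*=x$. Each $R_j=g_j^{-1}\gamma_j(y,x)$ is conjugate to $R_j^*$, so the quotient by the $R_j$ is a $*$-group. It suffices to show that the symmetrized set of the $R_j$ satisfies $C'(1/6)$. For then, by \cite[Theorem V.11.2]{LS}, $T$ embeds in the quotient and each non-trivial element of the kernel contains more than half of a relator, which no power of $y^{-1}y^x$ does.

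Modulo $Z$, the cyclic reduction of $R_j$ alternates between $x$ and the $T$-syllables $g_j^{-1},y^{e_1},\ld,y^{e_n}$ or, if $g_j\in Z$, the $T$-syllables $y^{2e_1},y^{e_2},\ldots,y^{e_{n-1}}$. Call the first of these, and its counterpart in $R_j^{-1}$, exceptional. Two consecutive unexceptional $T$-syllables determine the cyclic word $R_j^{\pm1}$ in which they lie and their position in it. Among any six consecutive $T$-syllables common to two of these cyclic words there are two consecutive ones that are unexceptional in both. As $Z$ is central, two members of the symmetrized set that have a common initial segment containing six $T$-syllables are therefore equal. Hence pieces have length less than $16$, whereas relators have length at least $198$.
\end{proof}

\begin{corollary}\label{cor:sc}
There are words $\xi,\nu$ in two letters, with all exponent sums zero, that have the following properties. Let $y,g$ be palindromes of a $*$-group $T$, where $y$ has infinite order.
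\begin{itemize}
\item[(a)] The group $T\times\gen{z}$, where $z$ is a palindrome of infinite order, embeds in a $*$-group in which $z$ is central and which contains a palindrome $x$ with $x^2=z$ and $x\dm \xi(y,x)=g$.
\item[(b)] The group $T$ embeds in a $*$-group that contains a palindrome $x$ with $x^2=1$ and $1\dm\nu(y,y^x)=g$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) Take an admissible word $\gamma$ with $n=100$ and $\sum e_i=0$, and set $\xi=x^{-50}y^{e_{51}}x\cdots y^{e_{100}}x$. If $x^2=z$ is central then $x\dm\xi=z^{-50}\gamma$, so we apply Lemma \ref{lem:sc} with $g_1=gz^{50}$.

(b) Take an admissible word $\gamma$ with $n=101$ and $e_{51}$ even, for which the sums of the $e_i$ over odd $i$ and over even $i$ both vanish. If $x^2=1$ and $y'=y^x$ then $\gamma=\nu^*\nu$, where $\nu(y,y')=y'^{\,e_{51}/2}y^{e_{52}}\cdots y'^{\,e_{101}}$. Apply Lemma \ref{lem:sc} with $z=1$.
\end{proof}

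We fix $\xi$ and $\nu$ from now on. Recall that the centre of the trefoil group $B_3=\pres{y,q}{yqy=qyq}$ is generated by $(qy)^3=(yqy)^2$. The next lemma shows that a single commutation relation can give an element a large centralizer.

\begin{lemma}\label{lem:centralizer}
For palindromes $y,\mu$ of a $*$-group set
\begin{equation}\label{eq:rad}
r=\mu y^{-1}\mu^{-1}y^{-1}\mu,\qquad a=ry,\qquad d=y^{-1}\mu y\mu^{-1}y\mu y^{-1}.
\end{equation}
\begin{itemize}
\item[(a)] If $[r,y]=1$ then $a$ and $d$ are palindromes that commute with $y$.
\item[(b)] Conversely, let $a,d,y$ be palindromes of a $*$-group $T$ such that $y$ commutes with $a$ and $d$, and $\gen{y,a^{-1}d}\cong\Z^2$. Then $T$ embeds in a $*$-group containing a palindrome $\mu$ for which (\ref{eq:rad}) holds with $r=ay^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $q=y^\mu$ and $\lambda=(qy)^3$. Then $\mu=rqy$ and $r\lambda=y^2dy^2$ identically. If $[r,y]=1$ then $q=y^{qy}$, that is, $yqy=qyq$. So $\lambda$, and hence $d$, commutes with $y$. The elements $r,d$ are visibly palindromes, and $a$ is a product of commuting palindromes.

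(b) Set $r=ay^{-1}$ and $\lambda=r^{-1}dy^4$, so $\gen{y,\lambda}\cong\Z^2$. Amalgamate $T$ with $B_3=\gen{y,q}$ along this subgroup by setting $\lambda=(qy)^3$. Let $g\mapsto\tilde g$ be the reversal of $B_3$ with $\tilde y=y$ and $\tilde q=q^y$. It fixes $qy$ and $\lambda$. In $T$ we have $y^*=ryr^{-1}$ and $\lambda^*=r\lambda r^{-1}$, so the rule $g^*=r\tilde gr^{-1}$ ($g\in B_3$) extends the reversal of $T$ to a reversal of the amalgam. Then $\mu=rqy$ is a palindrome and $y^\mu=q$, so the identities in (a) give (\ref{eq:rad}).
\end{proof}

Note that $r=\mu^{-1}\dm y^{-1}\mu$ is congruent to $\mu$. In $\Lambda$ we set
\[ b=p^2,\qquad \Delta=bsb,\qquad \ell=\Delta^2b^{-6}.\]
These are palindromes, conjugation by $\Delta$ interchanges $b$ and $s$, and $b$ is central in $\gen{p,\ell}$. The group $\Lambda^{\mathrm{ab}}$ is infinite cyclic, generated by $p$, and in it $s=p^2$, $\Delta=p^6$ and $\ell=1$. Since
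\begin{equation}\label{eq:classes}
\Delta=1\dm ps=s\dm b\qquad\text{and}\qquad \ell b^5=s^{-1}\dm\Delta,
\end{equation}
both $\Delta$ and $\ell b^5$ are congruent to $1$.

\begin{lemma}\label{lem:trefoil}
\begin{itemize}
\item[(a)] Let $h,k\in\gen{p,\ell}$. In any quotient of $\Lambda$ in which $h\dm\Delta=k$, the elements $h,k$ commute with $b$ and $s$, and $k=h\ell b^6$.
\item[(b)] Let $p,\ell,h$ be elements of a group $T$ and let $Z$ be a central subgroup. Suppose that $b=p^2$, $\ell$, $h$ generate a copy of $\Z^3$ that meets $Z$ trivially. Then $T$ is a subgroup of the amalgam
\[ T*_{\gen{b,\ell,h}\times Z}(B_3\times\gen{h}\times Z),\qquad B_3=\gen{b,s},\quad \ell=(bsb)^2b^{-6}.\]
In this group $Z$ is central, $p,s$ satisfy the relation of $\Lambda$, and $\Delta h\Delta=h\ell b^6$.
\end{itemize}
\end{lemma}

\begin{proof}
The element $h^\Delta=\Delta^{-2}k$ commutes with $b^\Delta=s$ and with $b$. Hence it commutes with $\Delta$, so it equals $h$. This proves (a), and (b) is immediate.
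\end{proof}

\section{Chains of commutation relations}\label{sec:chains}

A \emph{marked group} $(G,v)$ is a $*$-group $G$ together with a palindrome $v$ and an automorphism $g\mapsto g'$ that commutes with the reversal and satisfies $g''=g$. Embeddings of marked groups are to commute with these automorphisms, but need not preserve $v$. An example is the free group $F(v,v')$, whose elements can be evaluated in any marked group.

A \emph{chain} of \emph{length} $m\geq 1$ is a list $\mathcal{C}=(g_1,\ldots,g_{m+1};\epsilon)$, where each $g_i\in F(v,v')$ and the \emph{end} $\epsilon$ is $v$ or $v'$. Set
\[ k_0=1,\qquad k_i=(k_{i-1}^v)'\dm g_i\quad (1\leq i\leq m+1).\]
We say that $(G,v)$ \emph{satisfies} $\mathcal{C}$ if the following hold in $G$:
\[ [k_i,v^2]=1\quad (1\leq i\leq m),\qquad k_{m+1}=\epsilon.\]

Let $F$ be the free group with basis $a,d$. By a \emph{palindromic presentation} we mean one of the form
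\begin{equation}\label{eq:palpres}
Q=F/N=\pres{a,d}{a\dm t_1,\ t_2^*t_2,\ldots,\ t_m^*t_m}\qquad (m\geq 2,\ t_i\in F).
\end{equation}
Let $t_0=d^2a^{-1}d^{-1}$. We identify $\pres{a,d}{a\dm t_0}$ with $\Lambda$ by setting $a=s$, $d=p$. The relator $a\dm t_0$ has exponent sum $-1$ in $a$ and $2$ in $d$.

\begin{lemma}\label{lem:encode}
Given a presentation (\ref{eq:palpres}), a palindrome $\pi\in F$ and $\epsilon\in\{v,v'\}$, one can compute a chain $\mathcal{C}$ of length $m$ with end $\epsilon$, and a homomorphism $F\to F(v,v')$, with the following properties.
\begin{itemize}
\item[(a)] If $(G,v)$ satisfies $\mathcal{C}$ then the induced map $F\to G$ is a $*$-homomorphism whose kernel contains $[N,F]$.
\item[(b)] If $\pi$ and $a^{-1}d$ have infinite order in $Q$ then $\mathcal{C}$ is satisfied by some $(G,v)$ for which this kernel is $N$ and $v$ has infinite order.
\item[(c)] If $m=2$, $\epsilon=v'$, $t_1=t_0$, $t_2\in[F,F]$ and $\pi\in[N,F]$ then $v^3=1$ whenever $(G,v)$ satisfies $\mathcal{C}$.
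\end{itemize}
\end{lemma}

\begin{proof}
Let $y=v^2$ and $\mu=1\dm\nu(y,y')$, and define $r,a,d$ by (\ref{eq:rad}). This gives the homomorphism $F\to F(v,v')$, which we suppress from the notation. Since $r$ is congruent to $\mu$, we have $r=1\dm\sigma$ for an explicit word $\sigma$ in $y,y'$. Set $\omega=\sigma t_1$, $\xi=\xi(\pi,v)$ and $\Gamma=v\dm\xi$, and define
\[ g_1=\sigma,\qquad g_2=(vt_1)',\qquad g_{i+1}=(v\omega^*t_i)'\quad(2\leq i<m),\]
\[ g_{m+1}=\begin{cases}(v\omega^*)'\,t_m'\,\xi^{-1}&\text{if }\epsilon=v,\\ (v\omega^*)'\,t_m\,(\xi')^{-1}&\text{if }\epsilon=v'.\end{cases}\]

(a) Let $H=\gen{y,y'}\leq G$, which contains $a,d,\omega$ and is invariant under the reversal and under $g\mapsto g'$. We have $k_1=r$, so by Lemma \ref{lem:centralizer}(a) $a,d$ are palindromes that commute with $y$. Since $k^v\dm v=ky$ for every $k$, we have $k_2=\zeta'$, where $\zeta=a\dm t_1$. Thus $k_2$ commutes with $y'$ as well as with $y$, and so $k_2$ and $\zeta$ are central in $H$. Moreover $\zeta=y(r\dm t_1)=y\omega^*\omega$, so $y\dm\omega^*=\zeta$.

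Suppose that $k_i$ is central in $H$, where $2\leq i\leq m$. Then $k_i^v\dm v\omega^*=k_i\zeta$. If $i<m$ it follows that
\[ k_{i+1}=(k_i\,\zeta\, t_i^*t_i)'.\]
This commutes with $y'$ as well as with $y$, so $k_{i+1}$ and $t_i^*t_i$ are central in $H$. Finally, the relation $k_{m+1}=\epsilon$ reads
\begin{equation}\label{eq:end}
(k_m\zeta)'\,(t_m^*t_m)'=\Gamma\quad\text{if }\epsilon=v,\qquad\qquad (k_m\zeta)'\,t_m^*t_m=\Gamma'\quad\text{if }\epsilon=v'.
\end{equation}
Both $t_m^*t_m$ and $\Gamma$ commute with $y$, so by (\ref{eq:end}) both centralize $H$. Thus every relator of $Q$ is central in $H$, as required.

(b) Start with $Q\times\gen{y}$, where $y$ is a palindrome of infinite order. By Corollary \ref{cor:sc}(a) we may adjoin a palindrome $v$ with $v^2=y$ and $\Gamma=1$. By Lemma \ref{lem:centralizer}(b) we may then adjoin a palindrome $\mu$ satisfying (\ref{eq:rad}). By Corollary \ref{cor:sc}(b) we may then adjoin a palindrome $x$ with $x^2=1$ and $\mu=1\dm\nu(y,y^x)$. Set $g'=g^x$. Now $k_1=r$ commutes with $y$ and $\zeta=1$. The formulae above give $k_2=\cdots=k_m=1$, and (\ref{eq:end}) holds.

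(c) By (a) $\pi=1$ in $G$, so $\xi=1$ and $\Gamma=v$. Thus $v$, and hence $y$, centralizes $H$, and so $H$ is abelian. Then $\mu=1$, $a=y^{-1}$, $d=1$, so $\zeta=a^{-1}d^2=y$, $k_2=y'$ and $t_2=1$. Now (\ref{eq:end}) gives $v'=v^2v'^2$. Therefore $v'=v^{-2}$ and $v=(v')^{-2}=v^4$.
\end{proof}

We now come to the key step. One commutation relation is spent on creating a direct product inside $\gen{v,v'}$, after which the final relation of a chain yields two commutation relations in one of the factors.

\begin{lemma}\label{lem:shorten}
Let $\mathcal{C}=(g_1,\ldots,g_{m+1};\epsilon)$ be a chain with $m\geq 2$. Let $c$ be one of the words $(v^2v')^3$, $(v^2v'v^2)^3$, and for $g\in F(v,v')$ write $\hat g=g(c,c')$. Set
\[ f_i=\hat g_i^{\,v'}\quad(1\leq i\leq m-2),\qquad f_{m-1}=\hat g_{m-1}^{\,v'}\ \hat g_m'\ \hat g_{m+1}^{\,v},\]
let $K_0=1$ and $K_i=(K_{i-1}^v)'\dm f_i$, and consider the relations
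\begin{equation}\label{eq:upper}
[c,v^2]=1,\qquad [K_i,v^2]=1\quad(1\leq i\leq m-2),\qquad K_{m-1}=\hat\epsilon^{\,v}.
\end{equation}
\begin{itemize}
\item[(a)] If $(G,v)$ satisfies (\ref{eq:upper}) then $c$ is a palindrome of $G$ and $(G,c)$ satisfies $\mathcal{C}$.
\item[(b)] If $(T,c_0)$ satisfies $\mathcal{C}$ and $c_0$ has infinite order then $T$ embeds in a marked group $(G,v)$ that satisfies (\ref{eq:upper}) and in which $c=c_0$ and $\gen{v',c}\cong\Z^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $c$ commutes with $v^2$ and with its own cube root, it commutes with $v'$, and it is a palindrome. So $D=\gen{c,c'}$ centralizes $v^2$ and $v'^2$. It follows that
\begin{equation}\label{eq:conj}
k^{v}\dm g^{v}=(k\dm g)^{v},\qquad k^{v'}\dm g^{v'}=(k\dm g)^{v'}\qquad(k,g\in D).
\end{equation}
The subgroup $\gen{v^2,v'^2,v'v^2v'^{-1}}$ contains every word in $v^2,v'$ that has even exponent sum in $v'$. In particular it contains $c^2$ and $v'c^{-1}$. Hence, for $k\in D$,
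\begin{equation}\label{eq:key}
[k^{v'},v^2]=1\quad\Longrightarrow\quad [k,c^2]=1\ \text{ and }\ k^{v'}=k^c.
\end{equation}

We have $\hat k_i=(\hat k_{i-1}^c)'\dm\hat g_i\in D$. If $K_{i-1}=\hat k_{i-1}^c$ then, by (\ref{eq:conj}),
\begin{equation}\label{eq:step}
(K_{i-1}^v)'\dm\hat g_i^{\,v'}=\big((\hat k_{i-1}^c)'\big)^{v'}\dm\hat g_i^{\,v'}=\hat k_i^{v'}.
\end{equation}
So by induction, using (\ref{eq:key}), we have $K_i=\hat k_i^{v'}=\hat k_i^c$ and $[\hat k_i,c^2]=1$ for $i\leq m-2$. Let $h=\hat\epsilon\dm\hat g_{m+1}^{-1}\in D$. By (\ref{eq:conj}) and (\ref{eq:step}) the last relation of (\ref{eq:upper}) is equivalent to
\begin{equation}\label{eq:last}
\hat k_{m-1}^{v'}\dm\hat g_m'=h^v.
\end{equation}
Since $h^v$ and the elements of $D$ commute with $v^2$, so does $\hat k_{m-1}^{v'}$. By (\ref{eq:key}), $[\hat k_{m-1},c^2]=1$ and the left hand side of (\ref{eq:last}) equals $\hat k_{m-1}^c\dm\hat g_m'=\hat k_m'$. Thus $\hat k_m=(h')^{v'}$, and so $\hat k_m^{v'}=h'$, which commutes with $v^2$. By (\ref{eq:key}) again, $[\hat k_m,c^2]=1$ and $\hat k_m^c=h'$. Therefore $\hat k_{m+1}=h\dm\hat g_{m+1}=\hat\epsilon$, as required.

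(b) Let $e=z^3$, where $z=uy$ or $z=uyu$ according to the choice of $c$, and let $L=\pres{u,y}{[e,u]}$. This is a $*$-group in which $e$ is a central palindrome. We have $L^{\mathrm{ab}}\cong\Z^2$, so $\gen{y,e}\cong\Z^2$, and $L/\gen{e}=\gen{u}*\pres{z}{z^3}$. The subgroup $B=\gen{u,y^2}$ equals $\gen{u,zu^{-j}z}$, where $j=1$ or $2$. By normal forms in the free product, $B$ is free of rank two and $B\cap\gen{e}=1$. The subgroup $L_0=\gen{u,u^y,y^2}$ has index $2$ and does not contain $e$.

Let $C$ be the centralizer of $c_0^2$ in $T$ and form the central product
\[ M=(L_0\times C)/\gen{(e^2,c_0^{-2})}.\]
This $*$-group contains $B\times C$, and it contains $L$ if we identify $e$ with $c_0$. Let $x$ be a palindrome of order two that acts on $B\times T$ by interchanging $u$ and $y^2$ and by $g\mapsto g'$ on $T$. Set
\[ G=M*_{B\times C}\big((B\times T)\rtimes\gen{x}\big),\qquad g'=g^x,\qquad v=y^x.\]
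Then $v'=y$, $v^2=u$ and $c=e=c_0$. So $[c,v^2]=1$, and $k^{v'}=k^c\in T$ for all $k\in C$. Since $\hat k_1,\ldots,\hat k_m\in C$, (\ref{eq:step}) shows that $K_i=\hat k_i^c$ for $i\leq m-2$, and this commutes with $v^2$. Finally $h=(\hat k_m^c)'=(\hat k_m^{v'})'$, so both sides of (\ref{eq:last}) equal $\hat k_m'$.
\end{proof}

\begin{corollary}\label{cor:shorten}
Given a chain $\mathcal{C}$ with end $v$, one can compute a chain $\mathcal{D}$ of length $2$ with end $v'$, and $c\in F(v,v')$, with the following properties.
\begin{itemize}
\item[(a)] If $(G,v)$ satisfies $\mathcal{D}$ then $c$ is a palindrome of $G$ and $(G,c)$ satisfies $\mathcal{C}$.
\item[(b)] If $(T,c_0)$ satisfies $\mathcal{C}$ and $c_0$ has infinite order then $T$ embeds in a marked group $(G,v)$ that satisfies $\mathcal{D}$ and in which $c=c_0$ and $v$ has infinite order.
\end{itemize}
\end{corollary}

\begin{proof}
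A chain $(g_1,g_2;v)$ of length $1$ is satisfied by the same marked groups as $(g_1,g_2,1;v')$. Suppose that $\mathcal{C}$ has length $m\geq 2$, and apply Lemma \ref{lem:shorten} with $c=(v^2v'v^2)^3=v'\dm\delta$, where $\delta=v^4v'v^2$. The last two relations of the chain $(f_1,\ldots,f_{m-1},(\delta')^{-1};v)$ say that $[K_{m-1},v^2]=1$ and $K_{m-1}^v=c$. So the relations of this chain, which has length $m-1$, are equivalent to (\ref{eq:upper}). The result follows by induction.
\end{proof}

\section{Quotients of $\Lambda$ by one palindrome}\label{sec:Lambda}

For $g\in[F,F]$ let
\[ \Lambda_g=F/N_g=\pres{a,d}{a\dm t_0,\ g^*g},\qquad \widetilde\Lambda_g=F/\widetilde N_g=\pres{a,d}{a\dm t_0,\ [g^*g,a],\ [g^*g,d]}.\]
These $*$-groups are quotients of $\Lambda$ and have the same abelianisation as $\Lambda$. Each element of $[\Lambda,\Lambda]$ has a computable representative in $[F,F]$, obtained by multiplying any representative by a suitable power of $a\dm t_0$.

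\begin{theorem}\label{thm:Lambda}
Given a presentation (\ref{eq:palpres}) and a palindrome $\pi\in F$, one can compute $g\in[F,F]$ and a homomorphism $\phi:F\to[F,F]$ with the following properties.
\begin{itemize}
\item[(a)] The map $F\to\Lambda_g$ induced by $\phi$ is a $*$-homomorphism whose kernel contains $[N,F]$.
\item[(b)] If $\pi$ and $a^{-1}d$ have infinite order in $Q$ then this kernel is contained in $N$, and $g^*g$ has infinite order in $\widetilde\Lambda_g$.
\item[(c)] If $m=2$, $t_1=t_0$, $t_2\in[F,F]$ and $\pi\in[N,F]$ then $\Lambda_g$ is cyclic.
\end{itemize}
\end{theorem}

\begin{proof}
If $m=2$ apply Lemma \ref{lem:encode} with $\epsilon=v'$. If $m>2$ apply it with $\epsilon=v$ and then apply Corollary \ref{cor:shorten}. In either case we obtain a chain $\mathcal{C}$ of length $2$ with end $v'$, and a homomorphism $F\to F(v,v')$, for which statements (a),(b),(c) of Lemma \ref{lem:encode} hold. Apply Lemma \ref{lem:shorten} to $\mathcal{C}$ with $c=(v^2v')^3$ and write $f=f_1$. The relation $[c,v^2]=1$ implies $[c',v]=1$, and conversely, so (\ref{eq:upper}) is equivalent to
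\begin{equation}\label{eq:two}
[c',v]=1,\qquad f^*f=c'.
\end{equation}
Now set $v=\ell$ and $v'=\ell^p$ in $\Lambda$. Since $p^2$ commutes with $\ell$, conjugation by $p$ makes $\gen{v,v'}$ a marked group. Define
\[ h=1\dm p^{-5}v'vv'^2=b^{-5}c'v^{-1},\qquad k=1\dm pf=b\,f^*f,\qquad g=p^{-5}v'vv'^2\Delta f^{-1}p^{-1}.\]
Then $g\in[\Lambda,\Lambda]$, and the relation $g^*g=1$ is equivalent to $h\dm\Delta=k$. Let $\phi$ be the composite of $F\to F(v,v')$, the substitution of $c,c'$ for $v,v'$, and the map $F(v,v')\to[\Lambda,\Lambda]$ just defined. Choose representatives of $g,\phi(a),\phi(d)$ in $[F,F]$.

(a) By Lemma \ref{lem:trefoil}(a), in $\Lambda_g$ the element $h$ commutes with $v$, and $k=hvb^6=bc'$. These are the relations (\ref{eq:two}), so Lemmas \ref{lem:shorten}(a) and \ref{lem:encode}(a) apply.

(b) By Lemmas \ref{lem:encode}(b) and \ref{lem:shorten}(b) there is a marked group $(V,v)$ that satisfies (\ref{eq:two}), in which $\gen{v,c'}\cong\Z^2$, and for which the corresponding map $F\to V$ has kernel $N$. Form $T=(V\rtimes\gen{p})\times\gen{\eta}$, where $p,\eta$ have infinite order and $p$ acts by the automorphism of the marked group. For $j\in\{0,1\}$ set $\ell=v\eta^j$. Then the words $h,k$ in $p,\ell$ take the values
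\[ h=b^{-5}c'v^{-1}\eta^{8j},\qquad k=bc'\eta^{2ej},\]
where $e$ is the total exponent sum of $f$. Lemma \ref{lem:trefoil}(b) applies with $Z=\gen{\eta}$. It gives a homomorphism from $\Lambda$ to a group containing $T$, under which $h\dm\Delta$ takes the value $k\eta^{(9-2e)j}$, and so $g^*g$ takes the central value $\eta^{(9-2e)j}$. The case $j=0$ proves the first assertion and the case $j=1$ proves the second.

(c) We work in $\Lambda_g$. By Lemmas \ref{lem:shorten}(a) and \ref{lem:encode}(c) we have $c^3=c'^3=1$. By Lemma \ref{lem:trefoil}(a) $k=bc'$ commutes with $s$, and hence so does $b^3$. Now the quotient of $B_3=\gen{b,s}$ by the relation $b^3=1$ is $\mathrm{SL}(2,3)$, whose centre has order $2$. So in the quotient of $B_3$ by the relation $[b^3,s]=1$ the element $\ell^2$ is a power of $b^3$, and it is trivial because it has exponent sum zero. Hence $v^2=v'^2=1$ in $\Lambda_g$, and $c'=(v'^2v)^3=v$. Thus $c'^2=c'^3=1$, so $c'=1$. Then $k=b$ commutes with $s$, so $s=b$ and $p$ generates $\Lambda_g$.
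\end{proof}

Part (c) is available only when $m=2$, so we will apply Theorem \ref{thm:Lambda} twice: once to reduce to two relators and once to obtain the collapse. The next lemma provides the input. Let $U=\pres{u_1,\ldots,u_n}{\rho_1,\ldots,\rho_l}$, where $l\geq 1$. Let $\Phi$ be the free group with basis $u_0,u_1,\ldots,u_n$ and let $R$ be the normal closure of the $\rho_i$ in $\Phi$, so that $\Phi/R=\gen{u_0}*U$.

\begin{lemma}\label{lem:start}
There is a palindromic presentation $Q=F/N$, in which $a$ and $a^{-1}d$ have infinite order, and a homomorphism $\psi:\Phi\to F$ such that $[R,\Phi]\leq\psi^{-1}(N)\leq R$ and such that $\psi(t)^*\psi(t)$ has infinite order in $Q$ whenever $t\notin\gen{u_0}R$.
\end{lemma}

\begin{proof}
Let $U^*$ be a copy of the opposite group of $U$. The free product of $U^*$, $\gen{u_0}$ and $U$ has a reversal that fixes $u_0$ and interchanges $U$ and $U^*$. If $t\in\gen{u_0}*U$ is not a power of $u_0$ then $t^*t$ has infinite order, by normal forms in the splitting over $\gen{u_0}$. For $1\leq i\leq n$ adjoin an HNN stable letter $z_i=z_i^*$ with $z_iu_i=u_i^*z_i$, and then adjoin a free generator $a=a^*$. The elements $u_0,z_i,z_iu_i$ are palindromes.

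Apply Lemma \ref{lem:sc} with $z=1$, $y=a$ and write $d=a^x$. For the palindromes just listed use admissible words with $101$ exponents, all even. These are words in $a^2,d^2$. For the palindrome $1$ use a further admissible word with $103$ exponents, of which $e_{52}$ is odd. This has the form $a\dm t_1$ with $t_1\in F$. We obtain a $*$-group $T$ containing $\Phi/R$ in which $a$ and $a^{-1}d$ have infinite order, $a\dm t_1=1$, and each $u_i$ equals a word $\psi(u_i)$ in $a^2,d^2$.

Let $t_2,\ldots,t_m$ be the words $\rho$, $a\rho a^{-1}$, $d\rho d^{-1}$, where $\rho$ ranges over the $\psi(\rho_i)$. These are trivial in $T$, so there is a $*$-homomorphism $Q\to T$. This proves every assertion except $[R,\Phi]\leq\psi^{-1}(N)$. For that, observe that the relations $t_j^*t_j=1$ say that $\rho^*=\rho^{-1}$ and that $\rho$ commutes with $a^2$ and $d^2$.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
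There is an algorithm that takes a word $u$ in the generators of $U$ and returns $g\in[F,F]$ such that $\Lambda_g$ is cyclic if $u=1$ in $U$, and $g^*g$ has infinite order in $\widetilde\Lambda_g$ otherwise.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:Lambda} to the presentation $Q$ of Lemma \ref{lem:start}, with $\pi=a$, to obtain $g_0$ and $\phi_0$. These do not depend on $u$. Set
\[ t=[u,u_0,u_0,u_0],\qquad \tau=\phi_0\psi(t),\]
and apply Theorem \ref{thm:Lambda} to the presentation of $\Lambda_{g_0}$, with $\pi=\tau^*\tau$, to obtain $g$.

If $u=1$ in $U$ then $\psi([u,u_0])\in N$, so $\phi_0\psi([u,u_0,u_0])\in N_{g_0}$ and $\tau\in[N_{g_0},F]$. Hence $\tau^*\tau\in[N_{g_0},F]$, and $\Lambda_g$ is cyclic by part (c).

If $u\neq1$ in $U$ then $t\notin\gen{u_0}R$, because $\gen{u_0}$ is malnormal in $\gen{u_0}*U$. So $\psi(t)^*\psi(t)$ has infinite order in $Q$ and, by parts (a) and (b), $\tau^*\tau$ has infinite order in $\Lambda_{g_0}$. So does $a^{-1}d$, which generates the abelianisation. The result now follows from part (b).
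\end{proof}

\section{Cyclic presentations of the trivial group}\label{sec:trivial}

The link with cyclic presentations is that $\Lambda$ has a presentation with a single relator of the form $\theta(\rho)\rho$. Cyclic presentations with such defining words are redundant (see \cite{ChinyereWilliams}), and the following lemma puts the redundancy to use.

\begin{lemma}\label{lem:cyclic}
Given $g_1,g_2\in\Lambda$, one can compute $w\in F_2$ such that $G_2(w)$ is the quotient of $\Lambda$ by the relation $p\dm g_1=1\dm g_2$. Under this identification $x_0=p$, and $x_1$ is conjugate to $p^{-1}$.
\end{lemma}

\begin{proof}
In $F_2$ write $p=x_0$, $q=x_1^{-1}$, $b=p^2$, $s=q^2$ and $\rho=qbs$. Then $\theta(\rho)\rho=p^{-1}q^{bs}$. Eliminating $q=bsp(bs)^{-1}$ turns the relation $s=q^2$ into $sbs=bsb$, so $\pres{x_0,x_1}{\theta(\rho)\rho}=\Lambda$. In $\Lambda$ we have $\rho=\Delta p^{-1}$. The shift induces an automorphism of $\Lambda$, with $\theta(p)=q^{-1}=\Delta p^{-1}\Delta^{-1}$ and $\theta(s)=b^{-1}=\Delta s^{-1}\Delta^{-1}$. Hence $\theta(f)^{-1}=\Delta f^*\Delta^{-1}$ for all $f\in\Lambda$, where $*$ is the reversal of $\Lambda$.

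For $f\in F_2$ let
\[ w=\theta(f)^{-1}\rho f.\]
Then $\theta(w)w=(\theta(\rho)\rho)^f$, so $G_2(w)$ is the quotient of $\Lambda$ by $w=\Delta\,(p^{-1}\dm f)$, that is, by the relation $p^{-1}\dm f=\Delta^{-1}$. Now $p^{-1}$ is congruent to $p$, and $\Delta^{-1}$ is congruent to $1$ by (\ref{eq:classes}). So we can write $p\dm g_1=p^{-1}\dm f_1$ and $1\dm g_2=\Delta^{-1}\dm f_2$, and take $f$ to represent $f_1f_2^{-1}$.
\end{proof}

\begin{theorem}\label{thm:top}
Given $g\in[F,F]$, one can compute $w\in F_2$ such that $G_2(w)$ is perfect, $x_1$ is conjugate to $x_0^{-1}$ in $G_2(w)$, and the following hold.
\begin{itemize}
\item[(a)] If $\Lambda_g$ is cyclic then $G_2(w)$ is trivial.
\item[(b)] If $g^*g$ has infinite order in $\widetilde\Lambda_g$ then $x_0^i$ and $x_0^j$ are conjugate in $G_2(w)$ only when $i=j$. Moreover, there is a homomorphism $F\to G_2(w)$ whose kernel contains $[\widetilde N_g,[F,F]]$ and is contained in $\widetilde N_g$.
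\end{itemize}
\end{theorem}

\begin{proof}
In $\Lambda$ let $\mu=p\dm\xi(\ell,p)$ and define $r,a,d\in\gen{p,\ell}$ by (\ref{eq:rad}) with $y=\ell$. In this proof we evaluate elements of $F$, such as $t_0$ and $g$, at these $a,d$. Let $G$ be the quotient of $\Lambda$ by the relation
\begin{equation}\label{eq:top}
r\dm\Delta=k,\qquad\text{where } k=\ell b^5\dm g\,p\,t_0^{-1}.
\end{equation}
The left hand side is congruent to $p$ and, by (\ref{eq:classes}), the right hand side is congruent to $1$. All the congruences are explicit, so Lemma \ref{lem:cyclic} yields $w$ with $G=G_2(w)$.

If $p$ and $\ell$ commute then $\mu=d=p$, $r=p\ell^{-2}$, $a=p\ell^{-1}$, $t_0=\ell$ and $g=1$, and so
\begin{equation}\label{eq:abelian}
r\ell b^6=p\,\ell^{-1}b^6,\qquad k=\ell^{-1}b^6.
\end{equation}
By Lemma \ref{lem:trefoil}(a), in $G$ we have $[r,\ell]=1$ and $k=r\ell b^6$. So by (\ref{eq:abelian}) $p=1$, and hence $s=1$, in every quotient of $G$ in which $p,\ell$ commute. In particular $G$ is perfect.

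By Lemma \ref{lem:centralizer}(a), $a$ and $d$ are palindromes of $G$ that commute with $\ell$. As $b$ is central in $A=\gen{p,\ell}\leq G$, the relation $k=r\ell b^6$ can be written
\begin{equation}\label{eq:XY}
a\dm t_0=(\ell\,g^*g)^p.
\end{equation}
Let $H=\gen{\ell,\ell^p}$, which is normal in $A$ with cyclic quotient, and let $C$ be its centralizer in $A$, which is also normal. The left hand side of (\ref{eq:XY}) commutes with $\ell$ and the right hand side commutes with $\ell^p$, so both lie in $C$. Thus in $A/C$ we have $a\dm t_0=1$, and $g^*g=\ell^{-1}$ commutes with $a$ and $d$. Hence the map $F\to A/C$ factors through $\widetilde\Lambda_g$. Since $[F,F]$ maps into $H$, it follows that $[\widetilde N_g,[F,F]]$ has trivial image in $G$.

(a) If $\Lambda_g$ is cyclic then its central extension $\widetilde\Lambda_g$ is abelian, so $g^*g$ is trivial in it. Hence $\ell\in C$ and $H$ is abelian. Now $r\in pH$ commutes with $\ell$, so $p$ commutes with $\ell$. Therefore $G$ is trivial.

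(b) We construct a group in which (\ref{eq:top}) holds. Start with the $*$-group $\widetilde\Lambda_g=\gen{a,d}$ and set $\ell=(g^*g)^{-1}$, a central palindrome of infinite order. It is trivial in the abelianisation, which $a^{-1}d$ generates, so $\gen{\ell,a^{-1}d}\cong\gen{\ell,a}\cong\Z^2$. By Lemma \ref{lem:centralizer}(b) we may adjoin a palindrome $\mu$ satisfying (\ref{eq:rad}) with $y=\ell$ and $r=a\ell^{-1}$. Take the direct product with an infinite cyclic group $\gen{b}$ and use Corollary \ref{cor:sc}(a) to adjoin a palindrome $p$ with $p^2=b$ and $p\dm\xi(\ell,p)=\mu$. In the resulting group $T$ the element $b$ is central and $\gen{b,\ell,r}\cong\Z^3$. Both sides of (\ref{eq:XY}) are trivial in $T$, so $k=r\ell b^6$. By Lemma \ref{lem:trefoil}(b) there is therefore a homomorphism
\[ G\to M=T*_{\gen{b,\ell,r}}(B_3\times\gen{r}).\]
The composite $F\to G\to M$ has kernel $\widetilde N_g$, which completes the proof of the second assertion.

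In $T$ the element $b^i$ is conjugate only to itself. In $B_3\times\gen{r}$ it is conjugate to no other element of $\gen{b,\Delta^2,r}$, as one sees from the abelianisation and from the fact that distinct powers of a parabolic element of $\mathrm{PSL}(2,\Z)=B_3/\gen{\Delta^2}$ are not conjugate. By the conjugacy theorem for amalgams \cite[Theorem 4.6]{MKS}, $b^i$ and $b^j$ are conjugate in $M$ only when $i=j$. Since $b=x_0^2$, the first assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Corollary \ref{cor:dichotomy} and then Theorem \ref{thm:top}. If $u\neq1$ in $U$ then $x_0$ has infinite order, by Theorem \ref{thm:top}(b).
\end{proof}

The same construction shows that the class of subgroups of cyclically presented groups is as large as it could be.

\begin{theorem}\label{thm:embed}
Every finitely presented group embeds in a perfect group $G_2(w)$.
\end{theorem}

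\begin{proof}
Every finitely presented group embeds in a finitely presented acyclic group \cite[Theorem E]{BDM}, so it suffices to embed a group $U$ with $H_1(U)=H_2(U)=0$. Take $\psi,g_0,\phi_0$ as in the proof of Corollary \ref{cor:dichotomy}. Apply Theorem \ref{thm:Lambda} to $\Lambda_{g_0}$ with $\pi=a$ to obtain $g,\phi$, and apply Theorem \ref{thm:top} to $g$. Let $K$ be the kernel of the composite of $\phi\phi_0\psi$ with $F\to G_2(w)$. By Lemma \ref{lem:start} and parts (b) of the two theorems, $K\leq R$.

Set $R_0=R$ and $R_{i+1}=[R_i,\Phi]$. Then $\psi(R_1)\leq N$, $\phi_0\psi(R_2)\leq N_{g_0}$, $\phi\phi_0\psi(R_3)\leq N_g$ and $\phi\phi_0\psi(R_4)\leq[N_g,F]\leq\widetilde N_g$. Since $\phi(F)\leq[F,F]$, it follows that $R_5\leq K$. So the subgroup $\Phi/K$ of $G_2(w)$ is obtained from $\Phi/R$ by finitely many central extensions. Every central extension of $U$ splits, so the inclusion $U\to\Phi/R$ lifts through each of them in turn.
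\end{proof}

\section{Cyclically presented groups as connected LOG groups}\label{sec:LOG}

Noferini and Williams \cite[Section 6]{NW} characterize, in terms of the representer polynomial, the cyclically presented groups that abelianize to $\Z$. We now show that no further effective test can pick out the connected LOG groups among them. We use Simon's theorem \cite{Simon}, in the form given in \cite[Section 2]{GGS}: if $K$ is a connected LOG group then $K$ is the normal closure of an element $t$ such that every element of $H_2(K)$ is the image of a class in $H_2(\gen{t,c})$ for some $c$ that commutes with $t$. The idea of applying this to an HNN extension of a perfect group is due to Gonz\'alez-Acu\~na, Gordon and Simon \cite[Section 3]{GGS}, who treat arbitrary finite presentations.

\begin{theorem}\label{thm:LOG}
No algorithm decides, given $W\in F_2$ with $G_2(W)^{\mathrm{ab}}\cong\Z$, whether $G_2(W)$ is a LOG group. The same holds with `LOG group' replaced by `infinite cyclic group' or by `$k$-knot group', for any $k\geq1$.
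\end{theorem}

\begin{proof}
Let $U$ have unsolvable word problem. Given $u$, let $w$ be as in the proof of Theorem \ref{thm:main}, write $G=G_2(w)$, and rename its generators $y_0,y_1$. Set $W=w(x_0x_1,x_1x_0)$. Substituting $y_0=x_0x_1$, $y_1=x_1x_0$ and eliminating $x_1$ gives
\[ K=G_2(W)=\pres{G,x_0}{y_0^{x_0}=y_1}.\]
Since $G$ is perfect, $K^{\mathrm{ab}}\cong\Z$. If $u=1$ in $U$ then $K\cong\Z$, which is a $k$-knot group for every $k$. It therefore suffices to show that $K$ is not a LOG group when $u\neq 1$.

In that case $y_0,y_1$ have infinite order, so $K$ is an HNN extension. The exact sequence $H_2(K)\to H_1(\gen{y_0})\to H_1(G)=0$ shows that $H_2(K)\neq0$. By Simon's theorem it is enough to prove that if $t$ generates $K^{\mathrm{ab}}$ then the centralizer of $t$ is $\gen{t}$.

Such a $t$ acts on the Bass--Serre tree with odd translation length. Let $c$ commute with $t$. After multiplying by a power of $t$ we may assume that $c$ is trivial in $K^{\mathrm{ab}}$. Now $c$ acts on the axis of $t$ by a translation, and vertex stabilizers have trivial image in $K^{\mathrm{ab}}$, so $c$ fixes this axis pointwise. The edges of the tree are oriented, and each edge stabilizer has a preferred generator, conjugate to $y_0$; both choices are $K$-equivariant. For an edge $e$ of the axis write $c$ as the $j(e)$-th power of the preferred generator, so $j(te)=j(e)$.

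Identify the stabilizer of a vertex with $G$. The preferred generators of the edges that leave it are conjugate in $G$ to $y_0$, and those of the edges that enter it are conjugate to $y_1$, and so to $y_0^{-1}$. By Theorem \ref{thm:top}(b), as we move along the axis $j$ is unchanged at vertices where the orientation of the edges reverses, and $j$ changes sign at the other vertices. A period of $t$ contains an odd number of vertices and an even number of reversals. Hence $j(e)=-j(e)$, and so $c=1$, as required.
\end{proof}

\end{document}
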